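\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\mathrm e}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\fin}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\begin{center}{\Large\bf Integrability criterion for generalized Calogero-Moser systems}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

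\vspace{5mm}

\begin{abstract}
We consider Schr\"odinger operators whose potential is a finite sum of rational, trigonometric or elliptic Calogero-Moser terms. We prove that, apart from one-dimensional direct summands, such an operator has a complete set of quantum integrals with constant highest symbols if and only if it satisfies the locus condition at every singular hyperplane. The coupling constants are arbitrary and the potential need not be periodic. For restrictions of Calogero-Moser systems to parabolic strata this replaces Feigin's sufficient condition of integrability by a necessary and sufficient one. For integer multiplicities we obtain algebraic integrability, which proves the conjecture of Chalykh, Etingof and Oblomkov on generalized Lam\'e operators. We also obtain integrable elliptic systems with three types of particles.
\end{abstract}

\section{Introduction}

Quantum Calogero-Moser (CM) operators were attached to root systems by Olshanetsky and Perelomov \cite{OP}. Their potentials are rational, trigonometric or elliptic functions with second order poles on the mirrors. Uniform proofs of integrability rest on Dunkl operators, see Heckman \cite{He} for the rational case and Cherednik \cite{Che} for the elliptic one. Chalykh, Feigin and Veselov \cite{CFV1} discovered that the poles of an integrable operator need not form a Coxeter arrangement. Further families were found by Sergeev and Veselov \cite{SV}.

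Feigin \cite{F} obtained many such operators by restricting a rational CM operator to an intersection of mirrors. His theorem says that the restriction is integrable if the ideal of the corresponding parabolic stratum is invariant under the rational Cherednik algebra. Trigonometric and matrix versions are given in \cite{FVV}, which also refers to an elliptic version of the method. The invariance holds for special multiplicities only, and it is not necessary for integrability.

Another source of integrable operators is the locus conditions of \cite{Ch,CFV2}, which go back in dimension one to \cite{DG}. For integer multiplicities and rational or trigonometric potentials they imply algebraic integrability. Berest and Chalykh \cite{BC} allowed non-integer multiplicities on the mirrors of a symmetry group of the potential and proved integrability of all the resulting rational operators. In the opposite direction, Taniguchi \cite{T} showed that a non-integer multiplicity forces the symbols of the integrals to be invariant under the corresponding reflection. The question of exactly which generalized CM operators are integrable is stated as open in \cite{BC}, already for rational potentials.

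Less was known for elliptic potentials. Chalykh, Etingof and Oblomkov \cite{CEO} conjectured that every periodic elliptic operator with integer multiplicities which satisfies the locus conditions is algebraically integrable. In dimension one this is a theorem of Gesztesy and Weikard \cite{GW}. In \cite{CEO} the conjecture was proved for operators already known to be Liouville integrable in a strong sense. Liouville integrability was established for particular families, for instance by Khodarinova \cite{Kh} for the deformed system of type $A$; see also \cite{HLNR} for difference operators with two types of particles.

In the present paper we show that the locus conditions are necessary and sufficient for integrability in the rational, trigonometric and elliptic cases, for arbitrary multiplicities (Theorem \ref{th1}). This contains the integrability statements of \cite[Theorem 5]{F} and \cite[Theorem 3.5]{BC}. We also find the growth and the rank of the algebra of integrals which we construct (Theorem \ref{th2}), and the conjecture of \cite{CEO} follows.

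The integrals arise as endomorphisms of a right module over a sheaf of spherical Cherednik algebras. Such modules were used in the rational case in \cite{BC}, and ideals of differential operators on an elliptic curve were related to CM systems in \cite{BN}. The sheaves of Cherednik algebras are due to Etingof \cite{Et}, and elliptic CM integrals were realized as their global sections in \cite{EFMV}. Our main step is to show that the obstructions to lifting a polynomial in $n$ momenta to an integral lie in a graded module of dimension less than $n$, so that most polynomials do lift. In the elliptic case this uses a formal Bloch function in the spirit of \cite{Kr}.

The plan of the paper is the following. The main theorems are stated in Section \ref{sec2}. Section \ref{sec3} contains the local analysis near one hyperplane. We prove necessity of the locus conditions in Section \ref{sec4} and construct the integrals in Section \ref{sec5}. In Section \ref{sec6} we apply the criterion to restricted CM systems, and in Section \ref{sec7} to systems with three types of particles.

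\section{Locus conditions and integrability}\label{sec2}

Let $V=\C^n$ with the standard bilinear form $(\cdot,\cdot)$, and let $\p_\eta$ be the derivative along $\eta\in V$. Let $\wp(z)$ denote $z^{-2}$, $\sinh^{-2}z$ or a Weierstrass function, and let $\Omega\subset\C$ be its group of periods. A {\it generalized CM operator} is
\begin{equation}\label{L}
L=\Delta-u,\qquad u=\sum_{\alpha\in\mathcal A} g_\alpha\,\wp\big((\alpha,x)+b_\alpha\big),
\end{equation}
where $\mathcal A$ is a finite family of vectors with $(\alpha,\alpha)\ne0$, repetitions being allowed, and $g_\alpha,b_\alpha\in\C$. Such a sum is bounded away from the poles of its terms. So if the sum has no poles, then it is bounded by the maximum principle on generic parallel lines, and hence is constant.

An affine hyperplane $H$ is {\it singular} if $u$ has a pole along it. Write its equation as $t=0$, where $t=(e,x)+\mathrm{const}$ and $(e,e)=1$, and let $s_H$ be the orthogonal reflection in $H$. The {\it multiplicity} $k_H$ is defined, up to the change $k\to-1-k$, by the regularity of $u-k_H(k_H+1)t^{-2}$ at generic points of $H$. Integer multiplicities are taken to be positive. The {\it locus condition} at $H$ is
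\begin{equation}\label{locus}
u(x)-u(s_Hx)=\begin{cases}0&\text{if } k_H\notin\Z,\\ O(t^{2k_H+1})&\text{if } k_H\in\Z.\end{cases}
\end{equation}
We call $H$ {\it split} if every singular hyperplane is parallel or orthogonal to $H$. In this case $L$ is the sum of an ordinary differential operator in $t$ and an operator on $H$.

Let $S=\C[p_1,\dots,p_n]$ be the ring of polynomials in the momenta. We say that $L$ is {\it integrable} if there are pairwise commuting differential operators $L_1=L,\dots,L_n$ with meromorphic coefficients whose highest symbols are algebraically independent elements of $S$.

\begin{theorem}\label{th1}
The operator \eqref{L} is integrable if and only if the locus condition \eqref{locus} holds at every singular hyperplane which is not split.
\end{theorem}

\begin{remark}\rm
The integrals in \cite{F,BC,CEO} have constant highest symbols. This requirement cannot be dropped from the criterion, since in the plane any $L$ with a homogeneous potential of degree $-2$ commutes with its angular part. Split hyperplanes have to be excluded because every operator is integrable when $n=1$.
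\end{remark}

Let $K$ be a differential field of meromorphic functions on $V$ and let $\cD=K[\p_1,\dots,\p_n]$. For a commutative subalgebra $A\subset\cD$ the ring $K\otimes A$ acts on $\cD$ by $(f\otimes P)Q=fQP$. The maximal number of linearly independent elements of this module is the {\it rank} of $A$. If $A$ is finitely generated, the rank is the dimension of the space of local joint eigenfunctions for generic eigenvalues \cite{BEG}. The operator $L$ is {\it algebraically integrable} if $L_1,\dots,L_n$ lie in a finitely generated commutative algebra of rank one. Below the subscript $\le d$ refers to the order of operators or to the degree of polynomials.

\begin{theorem}\label{th2}
Suppose that \eqref{locus} holds at all singular hyperplanes. Then there exist a finite group $W\subset O(V)$, generated by the linear parts of some of the reflections $s_H$ with $k_H\notin\Z$, and a commutative algebra $A\ni L$ of differential operators with highest symbols in $S^W$, such that
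\begin{equation}\label{growth}
\dim A_{\le d}=\dim S^W_{\le d}+O(d^{\,n-1}).
\end{equation}
The coefficients of these operators are rational in the functions $\wp((\alpha,x))$, $\wp'((\alpha,x))$. The operator $L$ is integrable, and $L_1,\dots,L_n$ can be chosen in a finitely generated subalgebra of $A$ of rank $|W|$.
\end{theorem}

The generalized Lam\'e operators of \cite{CEO} are, up to sign, elliptic operators \eqref{L} which have integer multiplicities, satisfy \eqref{locus} at all singular hyperplanes, and for which $\mathcal A$ generates a lattice of rank $n$. For them $W$ is trivial, so we get the statement conjectured in \cite[Section 2]{CEO}.

\begin{cor}
Every generalized Lam\'e operator is algebraically integrable.
\end{cor}

The case without periodicity is not empty. For example, let $n=1$, let $\zeta$ be a primitive cube root of unity and let $b_0+b_1+b_2=0$. Then $u=2\sum_{j=0}^2\zeta^{2j}\wp(\zeta^jx+b_j)$ with generic $b_0,b_1$ satisfies \eqref{locus} for any $\Omega$, because the three arguments add up to zero and $\wp'$ is odd.

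\section{Formal series near a singular hyperplane}\label{sec3}

Fix $k\in\C$ and put $\kappa=k(k+1)$. The equation $\phi''=(1+\kappa z^{-2})\phi$ has the formal solution
$$
\phi(z)=\ee^z\sum_{j\ge0}a_jz^{-j},\qquad a_0=1,\quad a_{j+1}=\frac{j(j+1)-\kappa}{2(j+1)}\,a_j .
$$
Let $E=\ee^z\C((z^{-1}))$ and $E_k=\C[z^2]\phi+\C[z^2]z\phi'\subset E$. Thus $E_0=\ee^z\C[z]$.

\begin{lemma}\label{lem1}
(a) We have $E=E_k\oplus\ee^zz^{-1}\C[[z^{-1}]]$, and $E_k$ is preserved by $z^2$, $z\p_z$ and $\p_z^2-\kappa z^{-2}$.

(b) If $k\in\Z_{>0}$ then $z^kE_k\subset E_0$ and $z^kE_0\subset E_k$.

(c) For $m\ge0$ we have $z^{2m+1}\phi\in E_k+\ee^z(r_mz^{-1}+O(z^{-2}))$, where
$$
r_m=\prod_{j=0}^m\frac{2j+1}{2j+2}\big(j(j+1)-\kappa\big).
$$
\end{lemma}
{\bf Proof.} The series $z^{2i}\phi$ and $z^{2i+1}\phi'$ have leading terms $\ee^zz^j$, $j\ge0$, each occurring once. This gives the decomposition. The invariance follows from the equation for $\phi$ and from the relations $[\ell,z^2]=4z\p_z+2$, $[\ell,z\p_z]=2\ell$ for $\ell=\p_z^2-\kappa z^{-2}$.

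Let $\langle f,g\rangle$ be the coefficient of $z^{-1}$ in $f(z)g(-z)$. The series $F=\phi(z)\phi(-z)$ and $\phi'(z)\phi'(-z)$ are even, and the Wronskian relation gives $\phi'(z)\phi(-z)=1+F'/2$. Hence $\langle E_k,E_k\rangle=0$. A series with leading term $\ee^zz^{-j-1}$ pairs non-trivially with one with leading term $\ee^zz^j$. So $E_k$ is its own orthogonal complement.

If $k\in\Z_{>0}$ then $a_j=0$ for $j>k$, whence $z^kE_k\subset E_0$. Then $z^kE_0$ is orthogonal to $E_k$, which proves (b). The coefficient of $z^{-1}$ in (c) equals $\langle z^{2m+1}\phi,\phi\rangle$, that is, the coefficient of $z^{-2m-2}$ in $F$. It is found from the equation $F'''=4(1+\kappa z^{-2})F'-4\kappa z^{-3}F$. \fin

Let now $\Oh=\C[[t,y]]$, where $y$ is a finite set of variables. Suppose that the $\p_\eta$, $\eta\in V$, act as constant vector fields, that $\p_e=\p_t$ for some $e$ with $(e,e)=1$, and that the {\it tangential} derivatives $\p_\eta$, $\eta\perp e$, involve only $y$. The number of variables $y$ may differ from $n-1$.

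Fix $\theta\in V$ with $(e,\theta)\ne0$. Let $\tilde y$ be the linear functions which are killed by $\p_\theta$ and equal $y$ at $t=0$. In the coordinates $t,\tilde y$ we have $\p_\theta=(e,\theta)\p_t$. Hence $\p_\theta$ is surjective on $\Oh[t^{-1},\log t]$, and for $f$ in this ring
\begin{equation}\label{reg}
\p_\theta f\in\Oh\quad\Longrightarrow\quad f\in\Oh .
\end{equation}

We consider series $\xi\in\Oh[t^{-1}]((\la^{-1}))$ as amplitudes of $\ee^{\la(\theta,x)}\xi$. Accordingly, $P*\xi$ denotes the action of a differential operator $P$ in which $\p_\eta$ is replaced by $\p_\eta+\la(\theta,\eta)$. In particular,
$$
L*\xi=\la^2(\theta,\theta)\xi+2\la T\xi,\qquad T=\p_\theta+\frac1{2\la}L .
$$
Put $\mu=\la(e,\theta)$ and $z=\mu t$. We can write uniquely
$$
\ee^z\xi=\sum_{d,\gamma}\mu^dy^\gamma\xi_{d,\gamma}(z),\qquad \xi_{d,\gamma}\in E .
$$
Define $\cM_k$ as the space of those $\xi$ whose components $\xi_{d,\gamma}$ all lie in $E_k$. It depends only on $\kappa$ and $\theta$, and $\cM_0=\Oh((\la^{-1}))$.

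\begin{lemma}\label{lem2}
(a) The space $\cM_k$ is a vector space over $\C((\la^{-1}))$, closed in the $\la^{-1}$-adic topology. The leading coefficients of its non-zero elements are exactly the non-zero elements of $\Oh$.

(b) It is preserved by the elements of $\Oh$ which are even in $t$, by tangential derivatives, by $t\p_t$ and by $\ell=\p_t^2-\kappa t^{-2}$.

(c) If $k\in\Z_{>0}$ then $t^k\cM_k\subset\cM_0$ and $t^k\cM_0\subset\cM_k$.

(d) If $w=v(y)t^{2m+1}+O(t^{2m+2})\in\Oh$ and $\xi=1+O(\la^{-1})\in\cM_k$, then
$$
w\xi\in\cM_k+r_m\,v(y)\,t^{-1}\mu^{-2m-2}+O(\la^{-2m-3}).
$$
\end{lemma}
{\bf Proof.} If $\xi=O(\la^j)$ then $\xi_{d,\gamma}=\ee^zO(z^{j-d})$. So by Lemma \ref{lem1}(a) an element $\xi=O(\la^j)$ of $\cM_k$ has no components with $d>j$, which says that its coefficient at $\la^j$ lies in $\Oh$. Conversely, let $\phi_i\in E_k$ have leading term $\ee^zz^i$. Then $\ee^{-z}\sum c_{i\gamma}\mu^{-i}y^\gamma\phi_i(z)$ lies in $\cM_k$ and has leading coefficient $\sum c_{i\gamma}t^iy^\gamma$. The space $\cM_k$ is closed because $E_k$ is closed in $E$.

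Since $d$ is bounded above, multiplication of $\xi\in\cM_k$ by a series in $\la^{-1}$ or in $t,y$ involves only finitely many terms in each component. So the rest of (a), as well as (b) and (c), follows from Lemma \ref{lem1}. In (d) the components of $\xi$ have $d\le0$, and the only one with $d=0$ is $\xi_{0,0}=\phi$. Thus $\ee^zw\xi$ equals $\mu^{-2m-1}v\,z^{2m+1}\phi$ plus components with $d\le-2m-2$. Modulo $\cM_k$ the latter contribute $O(\la^{-2m-3})$ by Lemma \ref{lem1}(a), and Lemma \ref{lem1}(c) applies to the first term. \fin

By (b) and (c), the operators $L$ and $T$ preserve $\cM_k$ whenever $u-\kappa t^{-2}\in\Oh$ and the locus condition holds at $t=0$.

\section{Necessity of the locus conditions}\label{sec4}

\begin{prop}\label{nec}
Suppose that $L$ commutes with $n$ differential operators with meromorphic coefficients whose highest symbols are algebraically independent elements of $S$. If \eqref{locus} fails at a singular hyperplane $H$, then $H$ is split.
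\end{prop}
{\bf Proof.} We work at a generic point of $H$ in orthonormal coordinates $t,y$. The part of $u$ which is odd in $t$ has the form $w=v(y)t^{2m+1}+\dots$ with $v\ne0$. The failure of \eqref{locus} means that $r_m\ne0$. Put $N=2m+3$ and $p_0=(e,p)$.

{\it Step 1: the monodromy symbol.} Consider formal sums $a=a_0+a_1+\dots$, where the $a_j$ are homogeneous in $p$ of degrees decreasing by one. Each $a_j$ is a polynomial in $t^{-1}$ and $\log t$ whose coefficients are power series in $t,y$ over $S[p_0^{-1}]$. These sums form an associative algebra under the usual product of symbols
$$
a\circ b=\sum_\gamma\frac1{\gamma!}\frac{\p^\gamma a}{\p p^\gamma}\frac{\p^\gamma b}{\p x^\gamma},
$$
and this algebra contains our differential operators. As before, $\p_p=\sum p_i\p/\p x_i$ is the derivative along $p$. It is surjective and has the property \eqref{reg}.

Choose $\xi=1+\xi_1+\xi_2+\dots$ with $2\p_p\xi_{j+1}=-L\xi_j$. Then $L\circ\xi=\xi\circ\Delta$. Let $\mathsf d$ be the derivation $\p/\p(\log t)$ of the algebra, and put $\nu=\mathsf d\xi\circ\xi^{-1}$.

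Let $P$ be one of the given operators. Then $b=\xi^{-1}\circ P\circ\xi$ commutes with $\Delta$, so $\p_pb_0=0$ and $2\p_pb_{j+1}=-\Delta b_j$. By \eqref{reg} all $b_j$ are power series, and therefore $\mathsf db=0$. Since $\mathsf dP=0$, this means that $[P,\nu]=0$.

{\it Step 2: the leading term of $\nu$.} Substitute $p=\theta$, where $(e,\theta)\ne0$, and let $k=k_H$. Suppose that $j<N$ and that there is $\zeta=\sum_{i\ge0}\zeta_i\la^{-i}\in\cM_k$ with $\zeta_i=\xi_i$ for $i\le j$. This is true for $j=0$. Then
$$
T\zeta=\p_\theta(\zeta_{j+1}-\xi_{j+1})\la^{-j-1}+O(\la^{-j-2}).
$$
On the other hand, Lemma \ref{lem2}(b),(d) gives
$$
T\zeta\in\cM_k-\frac{r_mv}{2p_0^{N-1}t}\,\la^{-N}+O(\la^{-N-1}).
$$
If $j+1<N$, then $\zeta_{j+1}-\xi_{j+1}\in\Oh$ by Lemma \ref{lem2}(a) and \eqref{reg}, so we can correct $\zeta$ and pass to $j+1$. For $j+1=N$ we obtain $\mathsf d\xi_N=\frac12r_mp_0^{-N}v(\tilde y)$, while $\mathsf d\xi_i=0$ for $i<N$. Hence $\nu=\nu_0+\nu_1+\dots$ with
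\begin{equation}\label{nu}
\nu_0=\tfrac12\,r_m\,p_0^{-N}v(\tilde y)\ne0 .
\end{equation}

{\it Step 3: the next two terms.} Write $f\equiv g$ if $f-g$ is a polynomial in $x$ with coefficients in $\C(p)$. We use a form of Berezin's lemma: if $g$ is a homogeneous polynomial in $p$ and $\p_p^rg=0$ for some $r$, then $g\equiv0$. This is clear in degree zero. In general, differentiating the equation in $p_i$ and then applying $\p_p$ gives $\p_p^{r+1}(\p g/\p p_i)=0$, and we use induction on the degree and Euler's formula.

For a function $a_0$ of $p$ let $\dot a_0$ be its gradient. Let $a$ and $b$ be commuting symbols, with $a_0$ independent of $x$. The top term of $[a,b]=0$ reads $\p_{\dot a_0}b_0=0$. If $b_0$ is also independent of $x$, the next two terms give
\begin{equation}\label{comm}
\p_{\dot a_0}b_1=\p_{\dot b_0}a_1,\qquad\text{and}\qquad
\p_{\dot a_0}b_2\equiv\p_{\dot b_0}a_2\ \text{ provided that } a_1\equiv b_1\equiv0 .
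\end{equation}
Group the potential as $u=\sum_iu_i((\beta_i,x))$ with pairwise non-proportional $\beta_i$, and put
$$
\Phi(a_0)=-\sum_i\frac{(\dot a_0,\beta_i)}{2(p,\beta_i)}\,u_i .
$$
Let $a$ be any of the $n$ given operators. For $b=L$ the relations \eqref{comm} give first $\p_pa_1=0$, so that $a_1\equiv0$, and then $\p_p(a_2-\Phi(a_0))\equiv0$. Clearing denominators and using Berezin's lemma we get $a_2\equiv\Phi(a_0)$.

Now take $b=\nu$. The $n$ gradients $\dot a_0$ are linearly independent over $\C(p)$. Hence $\nu_0$ does not depend on $x$, and $\nu_0=Cp_0^{-N}$ with $C\ne0$ by \eqref{nu}. Then \eqref{comm} gives $\nu_1\equiv0$ and
$\p_{\dot a_0}\nu_2\equiv\p_{\dot\nu_0}\Phi(a_0)=\p_{\dot a_0}\Phi(\nu_0)$. Therefore
$$
\nu_2\equiv\Phi(\nu_0)=\frac{NC}{2p_0^{N+1}}\sum_i\frac{(e,\beta_i)}{(p,\beta_i)}\,u_i .
$$
If $H$ is not split, then some $u_i$ has poles while $\beta_i$ is neither proportional nor orthogonal to $e$. This $u_i$ is not a polynomial, so infinitely many coefficients in the expansion of the right-hand side have a pole at $(p,\beta_i)=0$. This is impossible, because the coefficients of $\nu_2$ lie in $S[p_0^{-1}]$. \fin

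\section{Construction of quantum integrals}\label{sec5}

In this section we assume that \eqref{locus} holds at all singular hyperplanes.

\subsection{The configuration space}

The group $C=\C/\Omega$ is $\C$, $\C^*$ or an elliptic curve. Let $G'$ be the Zariski closure of the image of the map $V\to C^{\mathcal A}$, $x\mapsto((\alpha,x))_\alpha$. Then $u$ is a rational function on $G'$. Let $G$ be the quotient of $G'$ by the subgroup of translations preserving $u$. It is a vector group, an algebraic torus or an abelian variety, and the homomorphism $\iota:V\to G$ has Zariski dense image. We put $K=\C(G)$ and regard the $\p_\eta$ as invariant vector fields on $G$. Note that $\dim G$ may differ from $n$.

The letter $D$ will denote irreducible components of the polar divisor of $u$ on $G$. Each $D$ is a coset of a connected subgroup $G_D$ of codimension one. On the curve $C_D=G/G_D$ there is a flat local coordinate $t$ which vanishes at $D$ and satisfies $\p_\eta t=(e_D,\eta)$, $(e_D,e_D)=1$. Here $e_D$ is proportional to a vector of $\mathcal A$. By \eqref{L} the polar part of $u$ at $D$ is $k_D(k_D+1)t^{-2}$ with a constant $k_D$. We choose equal $k_D$ for equal polar parts and take integer $k_D$ positive.

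Let $\bar C_D$ be the completed curve, and let $h_D$ be a rational function on it with this polar part and no other poles. The difference $u-\sum h_D$ has no poles, so it is bounded as in Section \ref{sec2}. Thus
\begin{equation}\label{uh}
u=\sum_Dh_D+\mathrm{const}.
\end{equation}
Let $D^\circ$ be the set of points of $D$ lying on no other component. At such a point we complete $t$ by flat coordinates $y$ killed by $\p_{e_D}$. This is the setting of Section \ref{sec3}, and $u=k_D(k_D+1)t^{-2}+\sum_{j\ge0}u_j(y)t^j$ with regular functions $u_j$ on $D^\circ$.

\begin{lemma}\label{lem3}
We have $u_j=0$ for all odd $j$ if $k_D\notin\Z$, and for odd $j<2k_D$ if $k_D\in\Z$.
\end{lemma}
{\bf Proof.} By \eqref{locus} these functions vanish on $\iota(V)\cap D^\circ$. The map $V\to C_D$ is onto, so $\iota(V)\cap D$ is a coset of $\iota(V)\cap G_D$. It suffices to show that the Zariski closure $G_1$ of the latter group is $G_D$. The map $V\to G/G_1$ factors through a holomorphic homomorphism $C_D\to G/G_1$ with Zariski dense image. Both groups are of the same one of our three types, so this homomorphism is algebraic. Hence $\dim G/G_1\le1$ and $G_1=G_D$. \fin

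Call $\theta\in V$ {\it regular} if $(e_D,\theta)\ne0$ for all $D$. By Lemma \ref{lem3}, for regular $\theta$ the operators $L$ and $T$ preserve $\cM_{k_D}$ at every point of $D^\circ$.

Call $D$ a {\it mirror} if $k_D\notin\Z$. In this case the affine map $(t,y)\mapsto(-t,y)$ of the universal cover of $G$ preserves $u$. So it normalizes the group of periods of $u$ and descends to an involution $s_D$ of $G$. It acts on the fields $\p_\eta$ by the reflection of $V$ along $e_D$. Let $W$ be the group of transformations of $G\times V$ generated by the $s_D$. An element of $W$ which is trivial on $V$ is a translation of $G$ preserving $u$, so it is trivial. Thus $W\subset O(V)$. Since $W$ permutes the mirrors, it is generated by a finite set of involutions closed under conjugation. Such a group is finite by Dietzmann's lemma.

In the elliptic case put $X=G$. Otherwise $G$ is a homogeneous space of the linear algebraic group generated by the translations and $W$, so it has an equivariant projective completion $\bar G$. Let $X$ be an equivariant resolution of singularities \cite[3.9.1, 3.36]{Ko} of the closure of $G$ in $\bar G\times\prod_D\bar C_D$. This variety is rational, so $H^1(X,\cO_X)=0$.

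In all cases $X$ is a smooth projective variety with an action of $G$ and $W$. The fields $\p_\eta$ are regular on $X$, and there are $G$-equivariant morphisms $X\to\bar C_D$. By equivariance they are smooth over $C_D$, and the fibre containing $D$ is the closure $\bar D$. By \eqref{uh} the function $u$ is regular outside $\Sigma=\bigcup\bar D$.

\subsection{Dunkl operators and the ideal of symbols}

By a {\it chart} we mean a non-empty $W$-stable affine open set $U\subset X$. Put $k'_D=k_D$ for mirrors and $k'_D=0$ otherwise. Let $M(U)$ be the space of operators $Q\in\cD^W$ with coefficients regular on $U\setminus\Sigma$ and with the following property. For every $D$ meeting $U$, at all points of a dense open subset of $D$ and for all regular $\theta$,
$$
Q*\cM_{k'_D}\subset\cM_{k_D}.
$$
Define the algebra $B(U)$ in the same way by the condition $Q*\cM_{k'_D}\subset\cM_{k'_D}$. Then
$$
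L\,M(U)\subset M(U),\qquad M(U)B(U)\subset M(U).
$$
Applying an operator from $M(U)$ or $B(U)$ to a series with leading coefficient $1$, we see from Lemma \ref{lem2}(a) that its highest symbol has no pole along $D$. So this symbol lies in $(\C[U]\otimes S)^W$.

\begin{lemma}\label{lem4}
Every homogeneous element of $(\C[U]\otimes S)^W$ is the highest symbol of an operator from $B(U)$ which has poles only along mirrors.
\end{lemma}
{\bf Proof.} Consider a point of $D^\circ$, where $D$ is a mirror of multiplicity $k$. Put $\tau_0=1$ and $\tau_{j+1}=(\p_t+(-1)^jk/t)\tau_j$, so that $\tau_{2i}=\ell^i$ and $s_D(\tau_j)=(-1)^j\tau_j$. Let $\cN_D$ be the span of the operators $f\tau_jq$, where $f\in\Oh$ and $q$ is a polynomial in the tangential derivatives. We have
\begin{equation}\label{tau}
\p_t\circ f\tau_j+\frac kt\,s_D(f\tau_j)=f\tau_{j+1}+\Big(\p_tf+(-1)^jk\,\frac{s_D(f)-f}{t}\Big)\tau_j\in\cN_D .
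\end{equation}
Let $\cN\subset\cD$ consist of the operators which have poles in $U$ only along mirrors and lie in $\cN_D$ at the points of $U\cap D^\circ$, for all mirrors $D$. This is a $W$-stable $\C[U]$-module containing $1$.

Since $U$ is affine, there are rational functions $f_D$, regular on $U\setminus\bar D$, with polar part $1/t$ along $\bar D$. By \eqref{tau} the Dunkl operators (cf.\ \cite{Et})
$$
\nabla_\eta Q=\p_\eta\circ Q+\sum_{\text{mirrors }D}k_D\,(e_D,\eta)\,f_D\,s_D(Q)
$$
preserve $\cN$. They multiply the highest symbol by $(\eta,p)$. Thus all homogeneous elements of $\C[U]\otimes S$ are symbols of elements of $\cN$. Averaging over $W$ gives invariant operators with prescribed invariant symbols. Finally, an $s_D$-invariant element of $\cN_D$ is a sum of operators $f\ell^iq$ and $f(t\p_t+k)\ell^iq$ with even $f$. So it preserves $\cM_k$ by Lemma \ref{lem2}(b). \fin

Let $Z=(X\times V)/W$. This normal variety is proper over $\mathrm{Spec}\,S^W$, and its ring of functions over a chart $U$ is $(\C[U]\otimes S)^W$. Let $\cJ(U)$ be the span of the highest symbols of the elements of $M(U)$.

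\begin{lemma}\label{lem5}
The spaces $\cJ(U)$ are the sections of a coherent sheaf of graded ideals $\cJ\subset\cO_Z$, which coincides with $\cO_Z$ over $X\setminus\Sigma$. For some $r$ it contains the polynomial $\delta(p)=\prod_D(e_D,p)^{2r}$.
\end{lemma}
{\bf Proof.} By Lemma \ref{lem4}, $\cJ(U)$ is an ideal. To prove coherence we check that $M(U_f)=\bigcup_jM(U)f^{-j}$ for non-zero $f\in\C[U]^W$. The inclusion $\supset$ holds because $f^{\pm1}\in B(U_f)$. Let $Q\in M(U_f)$ and let $j$ be large. Then $Qf^j$ is regular on $U\setminus\Sigma$, and its coefficients vanish to high order along any $D$ on which $f$ vanishes. If such a $D$ is not a mirror, then $Qf^j$ maps $\cM_0$ to $\cM_{k_D}$ by Lemma \ref{lem2}(c). If it is a mirror, then $Qf^j$ is a polynomial in $t\p_t$ and tangential derivatives with even coefficients, and we use Lemma \ref{lem2}(b). So $Qf^j\in M(U)$. Also $1\in M(U)$ if $U$ does not meet $\Sigma$.

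Take $L'\in B(U)$ with symbol $(p,p)$ as in Lemma \ref{lem4}. The operator $L'-L$ has order at most one, and its first order symbol $l$ is regular on $U$. Indeed, $l$ can have poles only along mirrors, and there $L'-L$ preserves $\cM_{k_D}$. If $Q\in M(U)$ has order $j$ and symbol $\sigma$, then $LQ-QL'\in M(U)$ has order at most $j+1$, and its symbol of this order is $2\p_p\sigma-l\sigma$. Hence $\p_p\cJ\subset\cJ$.

It follows that the zero set of $\cJ$ in $X\times V$ is invariant under the flow of $\p_p$. It is also contained in $\Sigma\times V$. A trajectory with momentum $p$ can stay in $\bar D$ only if $(e_D,p)=0$, because its image in $C_D$ moves with velocity $(e_D,p)$. So $\prod_D(e_D,p)^2\in S^W$ vanishes on the zero set, and the Nullstellensatz applies. \fin

\subsection{Formal Bloch functions}

This subsection is needed only in the elliptic case, when $G=\mathfrak g/\Lambda$ for a vector space $\mathfrak g$ and a lattice $\Lambda$. The preimage of $\Sigma$ in $\mathfrak g$ is a locally finite union of hyperplanes. Let $\mathcal F$ be the ring of meromorphic functions on $\mathfrak g$ with poles only on these hyperplanes. The points lying over the sets $D^\circ$ will be called {\it simple}.

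\begin{prop}\label{bloch}
For any regular $\theta$ there is a series $\xi=1+\sum_{j\ge1}\xi_j\la^{-j}$, $\xi_j\in\mathcal F$, which lies in $\cM_{k_D}$ at all simple points and satisfies
\begin{equation}\label{qp}
\xi(x+\gamma)=\chi(\gamma)\xi(x),\qquad\gamma\in\Lambda,
\end{equation}
for a homomorphism $\chi:\Lambda\to1+\la^{-1}\C[[\la^{-1}]]$.
\end{prop}
{\bf Proof.} Call a series from $\mathcal F[[\la^{-1}]]$ {\it $m$-admissible} if it lies in $\cM_{k_D}+O(\la^{-m-1})$ at all simple points. If its leading term is $f\la^{-j}$ with $j\le m$, then $f$ is entire by Lemma \ref{lem2}(a).

Suppose that $\xi=1+\dots+\xi_m\la^{-m}$ is $m$-admissible and satisfies \eqref{qp} modulo $\la^{-m-1}$ for some homomorphism $\chi$. For $m=0$ we take $\xi=\chi=1$. The series $T\xi=O(\la^{-1})$ has the same two properties. Its leading coefficient, if it occurs before $\la^{-m-1}$, is entire and periodic, hence constant. Subtracting multiples of $\xi$ and repeating this argument, we find $\varepsilon\in\la^{-1}\C[\la^{-1}]$ and $f\in\mathcal F$ such that
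$$
(T-\varepsilon)\xi=f\la^{-m-1}+O(\la^{-m-2}).
$$
At a simple point choose $g\in\Oh[t^{-1}]$ with $\xi+g\la^{-m-1}\in\cM_{k_D}+O(\la^{-m-2})$. Applying $T-\varepsilon$ we get
\begin{equation}\label{res}
f+\p_\theta g\in\Oh .
\end{equation}
So the restrictions of $f$ to the integral lines of $\p_\theta$ have no residues at simple points.

We claim that near any point of $\mathfrak g$ the equation $\p_\theta F=-f$ has a meromorphic solution with poles only on the hyperplanes. Choose affine coordinates $(a,b)$ centred at the point, with $\p_\theta=\p_a$. As $\theta$ is regular, the hyperplanes through the point are graphs $a=l_i(b)$. So a suitable small polydisc has a slice $a=a_0$ which does not meet them. Put $F=-\int_{a_0}^af\,da$. The periods of this integral vanish for generic $b$, hence for all $b$. Thus $F$ is holomorphic off the hyperplanes. It has poles of bounded order at their generic points, so it is meromorphic by Hartogs' theorem.

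By \eqref{reg} these local solutions differ by holomorphic functions. The additive Cousin problem on $\mathfrak g$ is solvable, so there is $\xi_{m+1}\in\mathcal F$ with the same polar parts. By \eqref{res} and \eqref{reg} we have $\xi_{m+1}-g\in\Oh$ at simple points. Hence $\xi'=\xi+\xi_{m+1}\la^{-m-1}$ is $(m+1)$-admissible by Lemma \ref{lem2}(a). It follows that
$$
\chi(\gamma)^{-1}\xi'(x+\gamma)-\xi'(x)=c_\gamma(x)\la^{-m-1}+O(\la^{-m-2})
$$
with entire functions $c_\gamma$, which form a $1$-cocycle of $\Lambda$. Since $G$ is a compact torus, the map $\Hom(\Lambda,\C)\to H^1(G,\cO_G)$ is onto. Therefore $c_\gamma(x)=\beta(\gamma)+h(x+\gamma)-h(x)$ with $\beta\in\Hom(\Lambda,\C)$ and $h$ entire. Replacing $\xi_{m+1}$ by $\xi_{m+1}-h$ and $\chi$ by $\chi\exp(\beta\la^{-m-1})$ completes the induction step. In the limit we get the required series, since $\cM_{k_D}$ is closed. \fin

\subsection{Counting the integrals}

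Define
$$
A=\{P\in\cD^W\mid PM(U)\subset M(U)\ \text{for all charts } U\}.
$$
This is an algebra containing $L$. We approximate it by the spaces
$$
A^s=\{P\in\cD^W\mid PM(U)_{\le j}\subset M(U)+\cD^W_{\le j+s}\ \text{for all } U,\,j\},\qquad s\in\Z .
$$
Clearly $\cD^W_{\le s}\subset A^s$, $A^{s-1}\subset A^s$ and $\bigcap_sA^s=A$.

Let $\cK$ be the quasi-coherent sheaf on $Z$ whose sections over any chart are $(K\otimes S)^W$. For $P\in A^s$ and $Q\in M(U)_{\le j}$ write
\begin{equation}\label{defect}
PQ=Q'+R,\qquad Q'\in M(U),\quad R\in\cD^W_{\le j+s}.
\end{equation}
Modulo $\cJ(U)$, the symbol of order $j+s$ of $R$ depends only on the symbol of order $j$ of $Q$. The resulting map commutes with restrictions and with right multiplication by $B(U)$. By Lemma \ref{lem4} it is a homomorphism of $\cO_Z$-modules
$$
\rho_P:\cJ\to\cK/\cJ
$$
of degree $s$. It vanishes if and only if $P\in A^{s-1}$. If $P\in\cD^W_{\le s}$, then $\rho_P$ is multiplication by the symbol of order $s$ of $P$. The sheaf $\cJ$ is locally generated in bounded degrees, and $\cK$ has no negative degrees. So $\rho_P=0$ for $s\ll0$, and $A^s=A$ for such $s$.

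Since $Z$ is normal and $X$ is complete, $\Hom(\cJ,\cJ)=H^0(Z,\cO_Z)=S^W$. Since $\cJ=\cO_Z$ over $X\setminus\Sigma$, we have $\Hom(\cJ,\cK)=(K\otimes S)^W$. Thus there is an exact sequence of graded modules
\begin{equation}\label{ext}
0\to S^W\to(K\otimes S)^W\to\Hom(\cJ,\cK/\cJ)\to\Ext^1_Z(\cJ,\cJ).
\end{equation}
The last module is finitely generated over $S^W$, because $Z$ is proper over $\mathrm{Spec}\,S^W$. Let $\Ob$ be its submodule of elements killed by a power of $\delta$. It is finitely generated and supported on a hypersurface, so
\begin{equation}\label{ob}
\sum_{s\le d}\dim\Ob_s=O(d^{\,n-1}).
\end{equation}

\begin{lemma}\label{lem6}
For $P\in A^s$ the class of $\rho_P$ in $\Ext^1_Z(\cJ,\cJ)$ belongs to $\Ob$.
\end{lemma}
{\bf Proof.} By Lemma \ref{lem5} we have $\cJ=\cO_Z$ where $\delta\ne0$. Hence
$$
\Ext^1_Z(\cJ,\cJ)[\delta^{-1}]=\big(H^1(X,\cO_X)\otimes S[\delta^{-1}]\big)^W,
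$$
and we must show that the class vanishes in this module. In the rational and trigonometric cases the module is zero.

Consider the elliptic case. In every chart choose $Q_U\in M(U)$ with symbol $\delta$, and let $r_U(x,p)$ be the symbol of order $\deg\delta+s$ of the remainder $R$ in \eqref{defect}. Our class is the obstruction to the additive Cousin problem on $X$ with the data $r_U/\delta$. It is enough to solve this problem at $p=\theta$ for each regular $\theta$.

Let $\xi$ be the series from Proposition \ref{bloch}. Consider a general point of an irreducible divisor in $U$. If the divisor is one of the $D$, put $\cM'=\cM_{k'_D}$ and $\cM=\cM_{k_D}$. Otherwise let both spaces be $\Oh((\la^{-1}))$. The map $Q_U:\cM'\to\cM$ multiplies leading terms by $\delta(\la\theta)\ne0$, so it is bijective by Lemma \ref{lem2}(a). Writing $\xi=Q_U*\zeta$ with $\zeta\in\cM'$ and using \eqref{defect}, we get for any $\varepsilon\in\C((\la^{-1}))$
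\begin{equation}\label{key}
(P-\varepsilon)*\xi\in\cM+\frac{r_U(x,\theta)}{\delta(\theta)}\,\la^s+O(\la^{s-1}).
\end{equation}
The left-hand side satisfies \eqref{qp}, so its leading coefficient is a meromorphic function on $X$. If this coefficient occurs at a power of $\la$ greater than $s$, then by \eqref{key} it has no polar divisors. Hence it is constant, and we can remove it by changing $\varepsilon$. After finitely many steps $(P-\varepsilon)*\xi=f\la^s+O(\la^{s-1})$ with $f\in K$. By \eqref{key} the function $f-r_U(x,\theta)/\delta(\theta)$ is regular on $U$ for every $U$. So $f$ solves the Cousin problem. \fin

\noindent{\bf Proof of Theorem \ref{th2}.} Fix $d$, and for $s\le d$ put $Y_s=(A^s\cap\cD^W_{\le d})/\cD^W_{\le s}$. Then $Y_d=0$, and $Y_s=A_{\le d}$ for $s\ll0$. We claim that the sequence
$$
0\to S^W_s\to Y_{s-1}\to Y_s\to\Ob_s
$$
is exact, where the last map sends $P$ to the class of $\rho_P$. This map is well defined by \eqref{ext} and Lemma \ref{lem6}. If the class vanishes, then $\rho_P=\rho_{P'}$ for some $P'\in\cD^W_{\le s}$ by \eqref{ext}, so $P-P'\in A^{s-1}$. The kernel of $Y_{s-1}\to Y_s$ consists of the symbols of degree $s$ which multiply $\cJ$ into itself, and these form $S^W_s$. This proves the claim. It also shows that the highest symbols of the elements of $A$ lie in $S^W$. Summing over $s$ we obtain
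$$
\dim S^W_{\le d}-\sum_{s\le d}\dim\Ob_s\ \le\ \dim A_{\le d}\ \le\ \dim S^W_{\le d},
$$
and \eqref{growth} follows from \eqref{ob}.

Next we prove that $A$ is commutative. In the elliptic case, for $P\in A$ the remainder in \eqref{defect} can be taken to be zero. Then the procedure in the proof of Lemma \ref{lem6} continues indefinitely and gives $P*\xi=\varepsilon_P\xi$ with $\varepsilon_P\in\C((\la^{-1}))$. So a commutator of two elements of $A$ kills $\xi$. Its highest symbol then vanishes at all regular $\theta$, and the commutator is zero.

In the other cases $G$ has a fixed point $o\in X$ by Borel's theorem, and $o\notin\Sigma$ since $G$ has no fixed points on $C_D$. The coefficients of $P\in A$ are regular at $o$, because $P=P\cdot1\in M(U)$ for charts not meeting $\Sigma$. All the fields $\p_\eta$ vanish at $o$, so evaluation of the coefficients at $o$ is an algebra homomorphism $A\to S$. It is injective since the highest symbols are constant.

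By \eqref{growth}, the exponents of the lexicographically leading monomials of the symbols of $A$ do not lie in a hyperplane. Hence $n$ of these symbols are algebraically independent, and we may include $(p,p)$ among them. This gives $L_1,\dots,L_n$.

It remains to find the rank. If $Q_1,\dots,Q_r\in\cD_{\le d_0}$ are independent over $K\otimes A$, then $r\dim A_{\le d}\le\dim S_{\le d+d_0}$ for all $d$. So $r\le|W|$ by \eqref{growth}. Conversely, take $|W|$ homogeneous polynomials which are linearly independent over $S^W$. Comparing highest symbols we see that the corresponding constant coefficient operators are independent over $K\otimes A$. So $A$ has rank $|W|$. The same comparison of growth bounds the number of elements of $A$ which are linearly independent over $\C[L_1,\dots,L_n]$. Hence some finitely generated subalgebra containing $L_1,\dots,L_n$ has the same field of fractions as $A$, and therefore the same rank. \fin

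\noindent{\bf Proof of Theorem \ref{th1}.} Necessity follows from Proposition \ref{nec}. For sufficiency we use induction on $n$. If there are no split hyperplanes, we apply Theorem \ref{th2}. If $H$ is split, then $L=(\p_t^2-u_1(t))+L'$, where $L'$ is an operator of the form \eqref{L} on $H$ satisfying the same assumption. The operator $L$ and the $n-1$ integrals of $L'$ form the required family. \fin

\section{Restricted Calogero-Moser systems}\label{sec6}

Let $\cR$ be a Coxeter root system with an invariant multiplicity function $c$. Let $\pi$ be an intersection of its mirrors, let $\cR_0$ be the set of roots orthogonal to $\pi$, and let $\hat\alpha$ be the projection of $\alpha$ to $\pi$. The restricted CM operator of \cite{F} is
\begin{equation}\label{restr}
\Delta_\pi-\sum_{\alpha\in\cR_+\setminus\cR_0}\frac{2c_\alpha}{(\alpha,x)}\,\p_{\hat\alpha},\qquad x\in\pi .
\end{equation}
By \cite[Proposition 2]{F}, for any $\pi$ and $c$ it is conjugate, by a product of powers of linear forms, to
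\begin{equation}\label{pot}
\Delta_\pi-\sum_H\frac{m_H(m_H+1)}{t_H^2}.
\end{equation}
Here $H=\{t_H=0\}$ runs over the hyperplanes cut out on $\pi$ by the mirrors, $t_H$ is normalized as in Section \ref{sec2}, and $m_H$ is the sum of $c_\alpha$ over the roots $\alpha\in\cR_+\setminus\cR_0$ vanishing on $H$. Theorem \ref{th1} gives the following.

\begin{cor}\label{cor2}
For arbitrary $\pi$ and $c$, the operator \eqref{restr} is integrable if and only if the operator \eqref{pot} satisfies the locus condition at all non-split singular hyperplanes.
\end{cor}

\subsection{Invariant strata}

By \cite[Theorem 1]{F}, the ideal of the orbit of $\pi$ is invariant under the rational Cherednik algebra if and only if
\begin{equation}\label{inv}
\sum_{\alpha\in\cR_0}\frac{c_\alpha(\alpha,a)(\alpha,b)}{(\alpha,\alpha)}=(a,b)\qquad\text{for all } a,b\in\pi^\perp .
\end{equation}
The next statement shows how the integrability in \cite[Theorem 5]{F} follows from our criterion, together with its trigonometric and elliptic versions (cf.\ \cite{FVV}).

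\begin{prop}\label{prop3}
Assume \eqref{inv}. If $\wp(z)\ne z^{-2}$, assume also that $\cR$ is reduced and crystallographic. Then the operator
\begin{equation}\label{ell}
\Delta_\pi-\sum_{\alpha\in\cR_+\setminus\cR_0}c_\alpha(c_\alpha+1)(\alpha,\alpha)\,\wp((\alpha,x)),\qquad x\in\pi,
\end{equation}
satisfies all the locus conditions and hence is integrable. For $\wp(z)=z^{-2}$ it coincides with \eqref{pot}.
\end{prop}
{\bf Proof.} Let $W_0$ be the reflection group of $\cR_0$. If a function $F$ is $W_0$-invariant, then on $\pi$ its gradient is tangent to $\pi$. Moreover, on $\pi$ we have by \eqref{inv}
\begin{equation}\label{lap}
\sum_{\alpha\in\cR_{0,+}}\frac{2c_\alpha\p_\alpha F}{(\alpha,x)}=\sum_{\alpha\in\cR_0}\frac{c_\alpha\p_\alpha^2F}{(\alpha,\alpha)}=(\Delta-\Delta_\pi)F .
\end{equation}

Let $x_0$ be a generic point of a polar hyperplane $H\subset\pi$ of a term of \eqref{ell}, and let $e\in\pi$ be its unit normal. The root system $\cR_1=\{\alpha\in\cR\mid(\alpha,x_0)\in\Omega\}$ spans $\pi^\perp\oplus\C e$. Let $W_1$ be its reflection group, and put $\cR'=\cR_{1,+}\setminus\cR_0$, $m=\sum_{\alpha\in\cR'}c_\alpha$ and $t=(e,x)$. The full CM potential of $\cR$ is invariant under the reflections in the hyperplanes through $x_0$ orthogonal to the roots of $\cR_1$. So for $x\in\pi$ the potential $u$ of \eqref{ell} satisfies
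\begin{equation}\label{loc}
u(x_0+x)=\sum_{\alpha\in\cR'}\frac{c_\alpha(c_\alpha+1)(\alpha,\alpha)}{(\alpha,x)^2}+g(x),
\end{equation}
where $g$ is the restriction of a holomorphic $W_1$-invariant germ.

For any Coxeter root system the sum of $c_\alpha c_\beta(\alpha,\beta)(\alpha,x)^{-1}(\beta,x)^{-1}$ over positive roots $\alpha\ne\beta$ is zero. Indeed, its product with $\prod_{\alpha>0}(\alpha,x)$ is an anti-invariant polynomial of too small degree. Subtracting these identities for $\cR_1$ and $\cR_0$ we get
$$
\sum_{\alpha\ne\beta\in\cR'}\frac{c_\alpha c_\beta(\alpha,\beta)}{(\alpha,x)(\beta,x)}+\sum_{\alpha\in\cR_{0,+}}\frac{2c_\alpha\p_\alpha F}{(\alpha,x)}=0,\qquad F=\sum_{\alpha\in\cR'}c_\alpha\log(\alpha,x).
$$
On $\pi$ we have $F=m\log t+\mathrm{const}$. So the first sum equals $m^2t^{-2}-\sum_{\cR'}c_\alpha^2(\alpha,\alpha)(\alpha,x)^{-2}$, and by \eqref{lap} the second equals $mt^{-2}-\sum_{\cR'}c_\alpha(\alpha,\alpha)(\alpha,x)^{-2}$. Thus the sum in \eqref{loc} is $m(m+1)t^{-2}$. In particular, the last assertion holds.

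If the restrictions to $\C e$ of all $W_1$-invariant polynomials are even, then $g$ is even in $t$ and \eqref{locus} holds. Otherwise let $j$ be the least odd number such that $t^j$ is the restriction of a homogeneous invariant $q$ on $\pi^\perp\oplus\C e$. By \eqref{lap} the invariant polynomial $\Delta q-\sum_{\cR_{1,+}}2c_\alpha(\alpha,x)^{-1}\p_\alpha q$ restricts to $j(j-1-2m)t^{j-2}$. By minimality $j=2m+1$. So $m$ is a non-negative integer and the odd part of $g$ is $O(t^{2m+1})$, as required. \fin

\subsection{Arbitrary strata in the $\mathcal A$-series}

Let $\cR$ be of type $A$, and let $\pi$ be given by equating the coordinates within blocks of sizes $n_1,\dots,n_r$. Condition \eqref{inv} says that every $n_i$ equals $1$ or $1/c$. The exact answer is wider.

\begin{prop}
Let $r\ge3$ and $c\ne0$. The operator \eqref{restr} is integrable if and only if $c\,n_in_j=\pm1$ whenever $n_i\ne n_j$.
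\end{prop}
{\bf Proof.} Let $x_i$ be the common coordinate in the $i$th block. The hyperplane $x_i=x_j$ has $m_H=cn_in_j$, and \eqref{pot} takes the form
$$
\sum_i\frac{\p_i^2}{n_i}-\sum_{i<j}\frac{g_{ij}}{(x_i-x_j)^2},\qquad g_{ij}=c\,(cn_in_j+1)(n_i+n_j).
$$
If $n_i=n_j$, the potential is symmetric in this hyperplane. If $cn_in_j=-1$, the hyperplane is not singular. In the remaining case it is singular, and it is not split because $g_{il}$ and $g_{jl}$ cannot both vanish for $l\ne i,j$. The normal derivative of the regular part of the potential vanishes on it if and only if for all such $l$
$$
0=\frac{g_{il}}{n_i}-\frac{g_{jl}}{n_j}=c\,n_l(n_i-n_j)\Big(c-\frac1{n_in_j}\Big).
$$
This vanishing is necessary for \eqref{locus}. It means that $m_H=1$, and then it is also sufficient. It remains to apply Corollary \ref{cor2}. \fin

\section{Elliptic systems with three types of particles}\label{sec7}

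Let $\wp$ be a Weierstrass function, and let $\omega_0=0,\omega_1,\omega_2,\omega_3$ be its half-periods. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be non-zero complex numbers with zero sum, and choose $a_1,\dots,a_n\in\{\epsilon_1,\epsilon_2,\epsilon_3\}$.

\begin{theorem}\label{th3}
For any $\gamma_0,\dots,\gamma_3\in\C$ the following operators are integrable:
\begin{align*}
L_A&=\sum_{i}a_i\p_i^2+\sum_{i<j}\frac{2\epsilon_1\epsilon_2\epsilon_3}{a_ia_j}\,\wp(x_i-x_j),\\
L_{BC}&=L_A+\sum_{i<j}\frac{2\epsilon_1\epsilon_2\epsilon_3}{a_ia_j}\,\wp(x_i+x_j)-\sum_{i}\sum_{s=0}^3\Big(\frac{\gamma_s}{a_i}-\frac{a_i}4\Big)\wp(x_i+\omega_s).
\end{align*}
They are algebraically integrable when all their multiplicities are integers.
\end{theorem}
{\bf Proof.} Since $a_i\ne0$ and $a_i+a_j\ne0$, both operators take the form \eqref{L} after rescaling the coordinates. We check \eqref{locus} and apply Theorem \ref{th2}. The potential is symmetric in the singular hyperplanes $2x_i\in\Omega$, and in the singular hyperplanes $x_i\pm x_j\in\Omega$ with $a_i=a_j$.

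Let $a_i\ne a_j$. By periodicity, and by sign changes for $L_{BC}$, it is enough to consider the hyperplane $x_i=x_j=x$. The coefficient of $\wp(x_i-x_j)$ in $u$ is $2(a_i+a_j)$, so the multiplicity is $1$. We need the derivative $a_i\p_i-a_j\p_j$ of the sum of the other terms to vanish on the hyperplane. The terms involving a third particle cancel in pairs, which settles the case of $L_A$. For $L_{BC}$ there remains
$$
(a_i^2-a_j^2)\Big(2\wp'(2x)-\frac14\sum_{s=0}^3\wp'(x+\omega_s)\Big),
$$
which is zero because $4\wp(2x)=\sum_s\wp(x+\omega_s)$. \fin

The rational limit of $L_A$ is the operator of Gaiotto and Rap\v c\'ak \cite{GR}, and a rational $BC$ version was introduced in \cite{BC}. When only two types of particles are present, Theorem \ref{th3} gives elliptic versions of the classical series of \cite{SV} and \cite[Section 4]{F} with a complex deformation parameter. In the $BC$ case it includes all four Inozemtsev couplings.

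\section*{Concluding Remarks}

Theorem \ref{th1} reduces the classification of integrable operators \eqref{L} to solving the locus equations. We do not solve these equations; the known solutions are reviewed in \cite{BC,CEO}.

Our integrals come from a dimension count, which gives neither formulas for them nor their least orders. For central rational arrangements the algebra of symbols is the algebra of quasi-invariants \cite{BC}. In the elliptic case we know only its growth \eqref{growth}, and it would be interesting to describe it exactly.

The method uses regularity of the potential at infinity, so it does not cover the additional quadratic potential considered in \cite[Section 5]{F}. It would also be natural to look for analogues of the criterion for matrix operators and for difference operators.

\begin{thebibliography}{99}

\bibitem{BN} D. Ben-Zvi, T. Nevins, {\it From solitons to many-body systems}, Pure Appl. Math. Q. 4 (2008).

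\bibitem{BC} Yu. Berest, O. Chalykh, {\it Deformed Calogero--Moser operators and ideals of rational Cherednik algebras}, Comm. Math. Phys. 400 (2023); arXiv:2002.08691.

\bibitem{BEG} A. Braverman, P. Etingof, D. Gaitsgory, {\it Quantum integrable systems and differential Galois theory}, Transform. Groups 2 (1997).

\bibitem{Ch} O. Chalykh, {\it Darboux transformations for multidimensional Schr\"odinger operators}, Russian Math. Surveys 53 (1998).

\bibitem{CEO} O. Chalykh, P. Etingof, A. Oblomkov, {\it Generalized Lam\'e operators}, Comm. Math. Phys. 239 (2003); arXiv:math/0212029.

\bibitem{CFV1} O. Chalykh, M. Feigin, A. Veselov, {\it New integrable generalizations of Calogero--Moser quantum problem}, J. Math. Phys. 39 (1998).

\bibitem{CFV2} O. Chalykh, M. Feigin, A. Veselov, {\it Multidimensional Baker--Akhiezer functions and Huygens' principle}, Comm. Math. Phys. 206 (1999); arXiv:math-ph/9903019.

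\bibitem{Che} I. Cherednik, {\it Elliptic quantum many-body problem and double affine Knizhnik--Zamolodchikov equation}, Comm. Math. Phys. 169 (1995).

\bibitem{DG} J. J. Duistermaat, F. A. Gr\"unbaum, {\it Differential equations in the spectral parameter}, Comm. Math. Phys. 103 (1986).

\bibitem{Et} P. Etingof, {\it Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017).

\bibitem{EFMV} P. Etingof, G. Felder, X. Ma, A. Veselov, {\it On elliptic Calogero--Moser systems for complex crystallographic reflection groups}, J. Algebra 329 (2011); arXiv:1003.4689.

\bibitem{F} M. Feigin, {\it Generalized Calogero--Moser systems from rational Cherednik algebras}, Selecta Math. 18 (2012); arXiv:0809.3487.

\bibitem{FVV} M. Feigin, M. Vasilev, M. Vrabec, {\it Generalised spin Calogero--Moser systems from Cherednik algebras}, arXiv:2509.14099.

\bibitem{GR} D. Gaiotto, M. Rap\v c\'ak, {\it Miura operators, degenerate fields and the M2-M5 intersection}, J. High Energy Phys. (2022).

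\bibitem{GW} F. Gesztesy, R. Weikard, {\it Picard potentials and Hill's equation on a torus}, Acta Math. 176 (1996).

\bibitem{HLNR} M. Halln\"as, E. Langmann, M. Noumi, H. Rosengren, {\it Higher order deformed elliptic Ruijsenaars operators}, arXiv:2105.02536.

\bibitem{He} G. J. Heckman, {\it A remark on the Dunkl differential-difference operators}, Progr. Math. 101 (1991).

\bibitem{Kh} L. A. Khodarinova, {\it Quantum integrability of the deformed elliptic Calogero--Moser problem}, J. Math. Phys. 46 (2005); arXiv:math-ph/0406066.

\bibitem{Ko} J. Koll\'ar, {\it Lectures on resolution of singularities}, Ann. of Math. Studies 166, Princeton, 2007.

\bibitem{Kr} I. M. Krichever, {\it Elliptic solutions of the Kadomtsev--Petviashvili equation and integrable systems of particles}, Funct. Anal. Appl. 14 (1980).

\bibitem{OP} M. A. Olshanetsky, A. M. Perelomov, {\it Quantum integrable systems related to Lie algebras}, Phys. Rep. 94 (1983).

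\bibitem{SV} A. N. Sergeev, A. P. Veselov, {\it Deformed quantum Calogero--Moser problems and Lie superalgebras}, Comm. Math. Phys. 245 (2004); arXiv:math-ph/0303025.

\bibitem{T} K. Taniguchi, {\it On the symmetry of commuting differential operators with singularities along hyperplanes}, Int. Math. Res. Not. (2004); arXiv:math-ph/0309011.

\end{thebibliography}

\end{document}
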